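\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\diag}{diag}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\done}{\hspace*{15pt}$\Box$\bigskip}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{nt}[theorem]{Note}
\newenvironment{defn}{\begin{dfn}\rm}{\end{dfn}}
\newenvironment{note}{\begin{nt}\rm}{\end{nt}}

\title{\bf Immersed Discs and the Independence of\\ Algebraic Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

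\begin{document}
\maketitle

\section{Introduction}

Knot concordance was invented by Fox and Milnor \cite{fm} in order to study
singular points of surfaces in four-space. The most familiar such points are
those of complex curves, so one would like to know which relations their links
satisfy in the concordance group.

\begin{defn}
An {\em algebraic knot} is the link of a singular point of a complex plane curve
at which the curve is locally irreducible. Equivalently \cite{en}, it is obtained
from the unknot by $k\geq1$ successive cablings with coprime parameters
$(p_1,q_1),\ldots,(p_k,q_k)$, where $p_i\geq 2$ is the winding number and
$$
q_1>p_1,\qquad q_{i+1}>p_{i+1}p_iq_i .
$$
\end{defn}

In 1976 Rudolph \cite{ru} asked whether the algebraic knots are linearly
independent in the concordance group. Two pieces of evidence come from the
Seifert form.

\begin{theorem}[L\^e \cite{le}, Litherland \cite{lit}]
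Concordant algebraic knots are isotopic. The positive torus knots are linearly
independent in the concordance group.
\end{theorem}

The Seifert form cannot settle the question, because Livingston and Melvin
\cite{lm} found non-trivial combinations of algebraic knots that are
algebraically slice. Miyazaki \cite{miy} proved that no non-trivial combination
is ribbon, so a negative answer would disprove the slice-ribbon conjecture.
Hedden, Kirk and Livingston \cite{hkl} used Casson--Gordon invariants to prove
independence for an infinite family of $(2,q)$ torus knots and $(2,q)$ cables of
the trefoil. Conway, Kim and Politarczyk \cite{ckp} extended this to families of
iterated torus knots in which all the $p_i$ equal one prime power and the $q_i$
satisfy arithmetic conditions. As far as we know, the general question has
remained open.

In this paper we approach it through immersed discs. The idea comes from
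Wieczorek's proof \cite{w} that Donaldson invariants have finite type. He blows
up the double points of an immersed sphere and works with the embedded sphere
that results. Each positive double point changes its class by twice an
exceptional class, and contributes a factor with leading coefficient one, so that
the number of these points controls what is lost. We apply the same operation to
the nodal disc bounded by {\em one} knot of a supposed relation. The blown up disc
carries exactly one abelian instanton of least energy, and this energy is
proportional to the number of double points. For an algebraic knot that number is
just small enough to exclude bubbling. We obtain a positive answer to Rudolph's
question.

\begin{theorem}\label{main}
The algebraic knots are linearly independent in the smooth concordance group.
More generally, no non-trivial linear combination of them bounds a smooth disc in
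a smooth integral homology 4-ball.
\end{theorem}

It follows that if all singular points of a 2-sphere in $S^4$ are cones on
algebraic knots or on their mirror images, then they occur in mirror pairs
(Theorem \ref{sphere}). Unlike the results of \cite{hkl,ckp}, ours says nothing
about topologically locally flat discs.

Blowups of double points were used with singular instantons by Kronheimer
\cite{kr}, and later by Daemi and Scaduto \cite{ds2} and Imori \cite{im}. The last
two papers are the closest to ours in method. They prove that $SU(2)$
representations of a torus knot group extend over every concordance. Counting the
ends of a moduli space of small energy against one reducible goes back to
Fintushel and Stern \cite{fs} and Furuta \cite{fu}, and our use of twisted
Alexander polynomials follows Casson and Gordon \cite{cg} and Kirk and Livingston
\cite{kl}. We add two things. We give each summand its own cylindrical end, which
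produces a representation that is irreducible on exactly two summands. We then
control its twisted signatures by a circle action on flat $U(3)$ connections. This
takes the place of the prime power hypotheses of Casson--Gordon theory.

\section{Representations of the group of a slice disc}

Here we describe the representations of an algebraic knot group whose
meridian is close to the identity. Then we state the result from gauge theory that
we need (Theorem \ref{gauge}). Its proof occupies the Appendix.

For an algebraic knot $K$ write $Y_K$ for its exterior, $\Delta_K$ for its
Alexander polynomial, and
$$
N(K)=p_kq_k,\qquad \tau_K(t)=\Delta_K(t)/(t-1).
$$
Put $u_0=p_1\cdots p_k$, and $u_i=q_ip_{i+1}\cdots p_k$, $v_i=p_iu_i$ for
$1\leq i\leq k$. The cabling formula for $\Delta_K$ and the inequalities between the
parameters give
\begin{equation}\label{tau}
\tau_K(t)=\frac{\prod_{i=1}^k(t^{v_i}-1)}{\prod_{i=0}^k(t^{u_i}-1)},
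\qquad u_0<u_1<v_1<u_2<\cdots<u_k<v_k=N(K).
\end{equation}
So every root of $\Delta_K$ is a root of unity of order at most $N(K)$, and
\begin{equation}\label{degree}
\deg\Delta_K\leq N(K)+1-u_0-u_1\leq N(K)-4 .
\end{equation}

If $g\in SU(2)$ has eigenvalues $e^{\pm ia}$ with $0\leq a\leq\pi$, set $|g|=a$.
This is the distance from $g$ to $1$ on the unit sphere, so $|gh|\leq|g|+|h|$. The
{\em angle} of a representation $\rho:\pi_1(Y_K)\to SU(2)$ is $|\rho(\mu)|$, where
$\mu$ is a meridian.

\begin{lemma}\label{reps}
Let $K$ be an algebraic knot and $N=N(K)$.
\begin{enumerate}
\item Every representation of angle less than $\pi/N$ is abelian.
\item For $\pi/N<a<2\pi/N$ there is exactly one conjugacy class of irreducible
representations $\rho$ of angle $a$. The restriction map
$H^1(Y_K;\ad\rho)\to H^1(\mu;\ad\rho)$ is injective.
\end{enumerate}
\end{lemma}
\pf We use induction on $k$. Let $K$ be the $(p,q)$ cable of $K'$, which is
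algebraic or trivial. Placing $K$ on the boundary of a tubular neighborhood $V$ of
$K'$ gives
\begin{equation}\label{split}
Y_K=Y_{K'}\cup_A V,
\end{equation}
where $A$ is an annulus. Let $x$ be a meridian of $K'$ and $y$ the core of $V$. The
core of $A$ is $y^p$, and $x$ is a product of $p$ conjugates of $\mu$.

Let $\rho$ have angle $a<2\pi/N$. Then $|\rho(x)|\leq pa<2\pi/q$. If $K'$ is
non-trivial, then $q>2N(K')$, and so $|\rho(x)|<\pi/N(K')$. In all cases $\rho$ is
therefore abelian on $Y_{K'}$, and it factors through the group
$\langle x,y\mid x^q=y^p\rangle$ of the $(p,q)$ torus knot. In that group $y$ is a
product of $q$ conjugates of $\mu$, and the meridian and longitude are
\begin{equation}\label{periph}
\mu=y^rx^s\quad(qr+ps=1),\qquad \lambda=y^p\mu^{-N}.
\end{equation}
Suppose that $\rho$ is irreducible. Then $\rho(x^q)=\rho(y^p)=\pm1$, while $\rho(x)$
and $\rho(y)$ are not central. Hence $|\rho(x)|=j\pi/q$ and $|\rho(y)|=j'\pi/p$ with
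positive integers $j,j'$. The bounds $|\rho(x)|\leq pa$ and $|\rho(y)|\leq qa$ say that
$j,j'\leq Na/\pi$. This proves the first statement, and shows that $j=j'=1$.

Let $\rho_\vartheta$ be the representation with $|\rho_\vartheta(x)|=\pi/q$ and
$|\rho_\vartheta(y)|=\pi/p$ in which the two axes make the angle $\vartheta\in[0,\pi]$.
Its angle $a$ satisfies
$$
\cos a=\cos\frac{r\pi}{p}\cos\frac{s\pi}{q}-\sin\frac{r\pi}{p}\sin\frac{s\pi}{q}\cos\vartheta .
$$
Both sines are non-zero, so $da/d\vartheta\neq0$ on $(0,\pi)$. The angle $a$ equals
$\pi/N$ at $\vartheta=0$, is never smaller than that, and is a multiple of $\pi/N$ at
$\vartheta=\pi$. Thus it takes each value in $(\pi/N,2\pi/N)$ exactly once.

Finally apply the Mayer--Vietoris sequence of (\ref{split}) with coefficients in
$\ad\rho$. Since $\Delta_{K'}(e^{2\pi i/q})\neq0$, the groups $H^0$ and $H^1$ of $Y_{K'}$ are
one dimensional and come from the axis of $\rho(x)$. Those of $V$ come from the axis
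of $\rho(y)$, and those of $A$ are $\bR^3$. The axes are independent, so the map to the
cohomology of $A$ is injective in both degrees and $H^1(Y_K;\ad\rho)=\bR$. The
derivative of $\rho_\vartheta$ changes the trace of $\mu$, so it spans this group and
restricts non-trivially to $\mu$.
\done

We now fix the notation for the rest of the paper. Let $K_1,\ldots,K_m$ and
$J_1,\ldots,J_n$ be two lists of algebraic knots, with repetitions allowed and
$m+n\geq1$. Assume that
\begin{equation}\label{relation}
J_1\#\cdots\#J_n\#(-K_1)\#\cdots\#(-K_m)
\end{equation}
bounds a smooth disc in a homology ball. Attach 3-handles to the ball along the
spheres that separate the summands, and extend the disc by a band through each
handle. The result is a cobordism $(Z,F)$ from the disjoint union of the $(S^3,K_i)$
to the disjoint union of the $(S^3,J_j)$. Here $H_1(Z)=H_2(Z)=0$, and $F$ is a
connected planar surface. Its exterior $E$ is diffeomorphic to the exterior of the
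disc. So $E$ has the homology of a circle, and $\partial E$ is the union of
$F\times S^1$ with the exteriors of all the knots.

Let $N$ be the largest value of $N(L)$ over both lists, and call an entry $L$ a
{\em top knot} if $N(L)=N$. Set
$$
\nu=2N-1,\qquad \zeta=e^{2\pi i/\nu},\qquad \xi=e^{\pi i/N}.
$$
Let $\theta$ be the abelian representation taking a meridian to
$\diag(\zeta,\zeta^{-1})$. By Lemma \ref{reps} a top knot $L$ has exactly one
further class of representations of angle $2\pi/\nu$, which we call $\rho_L$. The
other knots have none.

We identify $t\in S^1$ with the character taking a meridian to $t$. For a flat unitary
bundle $V$ on $E$, let $\sign(E;V)$ be the signature of the intersection form on
$H_2(E;V)$. By the signature theorem of \cite{aps}, it is locally constant in any
family of flat bundles that are acyclic on $\partial E$. For characters of prime
power order $E$ itself is acyclic \cite{cg}. Such characters are dense, so
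\begin{equation}\label{abelian}
\sign(E;\omega)=0\quad\mbox{if $\omega\neq1$ is not a root of any $\Delta_L$.}
\end{equation}
Lastly, let $B\subset S^1$ be the finite set of those $t$ for which one of
$\zeta^{\pm1}t$, $\xi^{\pm1}t$ is a root of unity of order at most $N$.

\begin{theorem}\label{gauge}
Let $T\subset S^1\setminus B$ be a finite set of roots of unity. One can assign
real numbers $h_L(t)$, $t\in T$, to the top knots so that the following holds.
For every top knot $L$ of either list there are a top knot $L'$ of the other list
and a representation $\varrho:\pi_1(E)\to SU(2)$ such that:
\begin{enumerate}
\item $\varrho$ is conjugate to $\rho_L$ on $Y_L$, to $\rho_{L'}$ on $Y_{L'}$, and to
$\theta$ on each of the remaining knot exteriors.
\item $|\sign(E;\varrho\otimes t)|=2\,(h_{L'}(t)-h_L(t))$ for all $t\in T$.
\end{enumerate}
\end{theorem}

\begin{note}
We do not claim that $\varrho\otimes t$ is acyclic on $E$ for generic $t$. This is
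what the prime power hypotheses provide in \cite{cg,kl}. The second statement will
serve in its place.
\end{note}

\section{Auxiliary lemmas}

\begin{defn}
For $t_0\in S^1$ let $R$ be the localization of $\bC[t]$ at $t-t_0$. Let $Y$ be a
compact submanifold of $E$ with a unitary representation $\varrho$, and let a
meridian act on $R$ by $t$. When the lengths are finite we set
$$
\ord_{t_0}(Y;\varrho)=\sum_i(-1)^{i+1}\len H_i(Y;\varrho\otimes R).
$$
\end{defn}

This number is additive in Mayer--Vietoris sequences. For a knot exterior $Y_L$ and
a character $\omega$ it is the order of $\tau_L(\omega t)$ at $t_0$. In particular
$\ord_{t_0}(Y_L;\theta)$ is the order of $\tau_L(\zeta t)\tau_L(\zeta^{-1}t)$. Also
$\theta\otimes t$ is acyclic on $Y_L$ for $t\notin B$.

\begin{lemma}\label{twisted}
For a top knot $L$, the number $\ord_{t_0}(Y_L;\rho_L)$ is the order of
$\tau_L(\xi t)\tau_L(\xi^{-1}t)$ at $t_0$. For $t\notin B$ the bundle
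$\rho_L\otimes t$ is acyclic on $Y_L$.
\end{lemma}
\pf On each of the three spaces $Y_{K'}$, $V$, $A$ of (\ref{split}), the conjugacy
class of $\rho_\vartheta$ does not depend on $\vartheta$. At $\vartheta=0$ it is the sum
of the characters $\xi$ and $\xi^{-1}$. Additivity gives the first statement. For the
second, let $\omega=\xi^{\pm1}t$ with $t\notin B$. Then $\omega^p,\omega^q,\omega^N$ differ
from $1$, and $\Delta_{K'}(\omega^p)\neq0$ because $\Delta_{K'}(t^p)$ divides $\Delta_L(t)$.
So all three spaces are acyclic.
\done

The next lemma is a form of the usual duality argument for Reidemeister torsion.

\begin{lemma}\label{parity}
Let $\varrho$ be a unitary representation of $\pi_1(E)$. Suppose that for all but
finitely many $t\in S^1$ the bundle $\varrho\otimes t$ is acyclic on $\partial E$ and
$\sign(E;\varrho\otimes t)=0$. Then $\ord_{t_0}(\partial E;\varrho)$ is even for every
$t_0\in S^1$.
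\end{lemma}
\pf Take all homology with coefficients in $\varrho\otimes R$. The ring $R$ is a
discrete valuation ring, with the involution that conjugates coefficients and
inverts $t$. The maps $H_i(E)\to H_i(E,\partial E)$ become isomorphisms over $\bC(t)$.
Let $d_i$ be the order at $t_0$ of the determinant of the induced map of free
quotients. By the exact sequence of the pair,
$$
\ord_{t_0}(\partial E;\varrho)\equiv\sum_i\Bigl(\len{\rm Tors}\,H_i(E)+
\len{\rm Tors}\,H_i(E,\partial E)+d_i\Bigr)\pmod 2 .
$$
Poincar\'e duality and universal coefficients show that ${\rm Tors}\,H_i(E,\partial E)$ and
${\rm Tors}\,H_{3-i}(E)$ have equal length, and that $d_i=d_{4-i}$. Only $d_2$ is left,
and it is the order of the determinant of the Hermitian intersection form.

Diagonalize this form over $\bC(t)$. That multiplies the determinant by a norm, which
has even order at $t_0$. The diagonal entries are real on $S^1$, and for all but finitely
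many $t$ their signs add up to $\sign(E;\varrho\otimes t)$. The sum is zero on both sides of
$t_0$, so an even number of entries change sign there. These are exactly the
entries of odd order.
\done

\begin{lemma}\label{rotate}
Let $f:S^1\to\bZ/2$ be non-zero at fewer than $2N$ points, and suppose that
$$
f(\xi t)+f(\xi^{-1}t)+f(\zeta t)+f(\zeta^{-1}t)=0\qquad\mbox{for all $t\neq\zeta^{\pm1}$.}
$$
Then $f=0$.
\end{lemma}
\pf The number $w=\zeta/\xi$ has order $2N\nu$, and $\zeta=w^{2N}$, $\xi=w^\nu$. Put
$g(t)=f(\xi t)+f(\zeta^{-1}t)$. The hypothesis says that $g(wt)=g(t)$ unless
$t=w^{\pm2N}$. Thus $g$ is constant on every orbit of multiplication by $w$, except
that the orbit of $1$ falls into two runs, of $4N$ and $2N\nu-4N$ points, on each of
which $g$ is constant. All these sets have at least $4N$ points, and $g$ is non-zero
at fewer than $4N$ points. So $g=0$.

This means that $f$ is invariant under multiplication by $\zeta\xi=w^{4N-1}$. Since
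$4N-1$ is prime to $2N$ and to $\nu$, the orbits of this rotation also have $2N\nu$
points. So $f=0$.
\done

The last lemma is essentially L\^e's argument \cite{le}.

\begin{lemma}\label{square}
Let $K$ and $J$ be algebraic knots. If every root of $\Delta_K\Delta_J$ has even
multiplicity, then $K=J$.
\end{lemma}
\pf A non-empty product of distinct polynomials $t^c-1$ has a simple root, namely a
primitive root of unity for the largest $c$. The exponents in (\ref{tau}) are
distinct, so $K$ and $J$ must have the same set of exponents. Listing it in increasing
order recovers the $u_i$ and $v_i$. These give $p_i=v_i/u_i$ and then $q_i$.
\done

\section{The independence of algebraic knots}

We can now prove the theorem announced in the introduction.

\medskip
\noindent{\bf Theorem \ref{main}} {\em The algebraic knots are linearly independent
in the smooth concordance group. More generally, no non-trivial linear combination of
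them bounds a smooth disc in a smooth integral homology 4-ball.}

\medskip
\pf A non-trivial combination can be written in the form (\ref{relation}) with no knot
appearing in both lists. Suppose that it bounds a disc. We reach a contradiction in
three steps:
\begin{enumerate}
\item For a suitable top knot $L$, the representation of Theorem \ref{gauge} has
$\sign(E;\varrho\otimes t)=0$ for all $t\notin B$.
\item The multiplicities of the roots of $\Delta_L\Delta_{L'}$ satisfy the relation
of Lemma \ref{rotate}.
\item The knots $L$ and $L'$ are equal.
\end{enumerate}

\noindent{\bf Step 1.}
Let $T$ contain one root of unity from each component of $S^1\setminus B$. Among the top
knots of both lists choose $L$ so that $\sum_{t\in T}h_L(t)$ is largest. Let $L'$ and
$\varrho$ be given by Theorem \ref{gauge}. Then
$$
\sum_{t\in T}|\sign(E;\varrho\otimes t)|=2\sum_{t\in T}\bigl(h_{L'}(t)-h_L(t)\bigr)\leq0,
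$$
so the signature vanishes on $T$.

For $t\notin B$ the bundle $\varrho\otimes t$ is acyclic on every knot exterior, by Lemma
\ref{twisted} and the remark before it. It is acyclic on $F\times S^1$ and on its boundary
tori, because the eigenvalues $\zeta^{\pm1}t$ of the meridian differ from $1$. So it is
acyclic on $\partial E$. The signature is therefore constant on each component of
$S^1\setminus B$, and hence zero.

\medskip
\noindent{\bf Step 2.}
Let $t_0\neq\zeta^{\pm1}$. Then $F\times S^1$ and the tori contribute nothing to
$\ord_{t_0}(\partial E;\varrho)$. By Lemmas \ref{twisted} and \ref{parity}, the function
\begin{equation}\label{even1}
\prod_{P=L,L'}\tau_P(\xi t)\tau_P(\xi^{-1}t)\ \cdot\prod_{{\rm other}\ P}
\tau_P(\zeta t)\tau_P(\zeta^{-1}t)
\end{equation}
has even order at $t_0$. Here $P$ runs over the entries of both lists. By (\ref{abelian})
we may also apply Lemma \ref{parity} to $\theta$, and find that
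\begin{equation}\label{even2}
\prod_{{\rm all}\ P}\tau_P(\zeta t)\tau_P(\zeta^{-1}t)
\end{equation}
has even order at $t_0$. In the product of (\ref{even1}) and (\ref{even2}), every entry
other than $L$ and $L'$ contributes a square. Let $f(t)$ be the multiplicity, modulo 2, of
$t$ as a root of $\Delta_L\Delta_{L'}$. It is also the order of $\tau_L\tau_{L'}$ modulo 2.
We obtain
$$
f(\xi t_0)+f(\xi^{-1}t_0)+f(\zeta t_0)+f(\zeta^{-1}t_0)=0 .
$$

\noindent{\bf Step 3.}
By (\ref{degree}), $f$ is non-zero at no more than $2N-8$ points. Lemma \ref{rotate}
gives $f=0$, and Lemma \ref{square} gives $L=L'$. But these knots belong to different
lists.
\done

\begin{theorem}\label{sphere}
Let $\Sigma$ be a 2-sphere in an oriented smooth homology 4-sphere. Suppose that $\Sigma$ is
smoothly embedded except at finitely many points, where it is the cone on an algebraic
knot or on the mirror image of one. Then each algebraic knot occurs as many times as its
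mirror image.
\end{theorem}
\pf Remove a regular neighborhood of an arc on $\Sigma$ that passes through all the
singular points, as in \cite{fm}. What remains is a smooth disc in a homology ball,
bounded up to orientation by the sum of the knots. Iterated torus knots are invertible,
so the mirror image of $K$ is $-K$. By Theorem \ref{main} all coefficients of the sum
vanish.
\done

\appendix
\section{Appendix: The proof of Theorem \ref{gauge}}

\subsection{Review of singular instantons}

Put $\alpha=1/\nu$, and fix a large integer $M$ divisible by $\nu$ and by the orders of the
elements of $T$. On each $(S^3,L)$ fix an orbifold metric with cone angle $2\pi/M$ along
$L$. We consider cobordisms $(W,S)$ between unions of these pairs, with $W$ and $S$
connected and oriented. We attach cylindrical ends and extend the orbifold metrics.

A connection will mean an orbifold $SU(2)$ connection whose holonomy around small meridians
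of $S$ tends to the class of $\diag(\zeta,\zeta^{-1})$, and which has a flat limit on each
end. Its energy is $\kappa(A)=\frac1{8\pi^2}\int{\rm tr}(F_A\wedge F_A)$. An instanton is an
anti-self-dual connection, and a trajectory is an instanton on $\bR\times(S^3,L)$.

The possible limits are $\theta$ and, for a top knot, $\rho_L$. They are non-degenerate. For
$\rho_L$ this is the last assertion of Lemma \ref{reps}. For $\theta$ it means
$\Delta_L(\zeta^2)\neq0$, which holds because $\zeta^2$ has order $\nu>N$.

We use four standard facts. The first three are due to Kronheimer and Mrowka
\cite{km1,km2}. See \cite{ds1,im} for reducible limits and rational $\alpha$, and
\cite{don} for gluing on cylindrical ends.

\begin{enumerate}
\item[(I)] {\em Topology.} On a closed pair the bundles are classified by two integers
$k,l$. If $S$ has genus $g$, the energy and the formal dimension are
$$
\kappa=k+2\alpha l-\alpha^2\,S\cdot S,\qquad \dim=8k+4l-3(1-b_1+b_+)-(2g-2).
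$$
On a pair with ends, two topological types with the same limits differ by a pair $(k,l)$.
Their energies differ by $k+2\alpha l$ and their dimensions by $8k+4l$. So the limits determine
the energy modulo $1/\nu$, and the limits, energy and dimension determine the type. An
instanton has $\kappa\geq0$, with equality only if it is flat.

\item[(II)] {\em Compactness.} A sequence of instantons of fixed energy has a subsequence
converging to an instanton on $(W,S)$ together with chains of trajectories on the ends and
bubbles. The energies add up, and a bubble carries a positive multiple of $1/\nu$. The same
holds when a neck $(S^3,L)$ is stretched.

\item[(III)] {\em Transversality and gluing.} There are arbitrarily small holonomy
perturbations, which on the ends vanish near the flat connections, that make all irreducible
solutions regular. Dimensions add across a break at an irreducible flat connection. A solution
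of total dimension one with one such break is the limit of exactly one end of a moduli space.
Two isolated solutions with a common irreducible limit glue to exactly one solution when the neck
is long.

\item[(IV)] {\em Flat bundles.} Let $V$ be a flat orbifold bundle, and let $\ind V$ be the
index of $d^*\oplus d^+$ on 1-forms with values in $V$. By the index theorem \cite{aps,fa},
it is a local integral plus one term for each end. The local integral depends on $V$ only through
the holonomy of a meridian. The term of an end depends only on the limit there. For an acyclic limit
it is an eta invariant, taken with opposite signs for incoming and outgoing ends. If $V$ is complex,
the limits are acyclic and the meridian has no eigenvalue $1$, then Hodge theory gives the complex
index as
\begin{equation}\label{index}
\ind V=-\tfrac12\bigl({\rm rank}\,V\cdot\chi(W\setminus S)+\sign(W\setminus S;V)\bigr).
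\end{equation}
\end{enumerate}

All our moduli spaces will have energy below $1/\nu$, so bubbles never occur. The possible
energies form a discrete set. Hence, for small perturbations, solutions still have $\kappa\geq0$ and
non-constant trajectories have $\kappa>0$.

\subsection{Blowing up the double points}

Reversing the orientations of $Z$ and $F$ exchanges the two lists. So we may suppose that the
given top knot is $K=K_1$.

A generic perturbation of the parametrization of the singular branch is an immersed complex disc in
$B^4$ with boundary $K$. It has $\delta=\frac12\deg\Delta_K$ double points \cite[\S10]{mil}, all
of them positive. Blowing them up gives an embedded disc
$$
D\subset X=B^4\,\#\,\delta\,\overline{\bC P}{}^2,\qquad [D]=2e_1+\cdots+2e_\delta,
$$
for a suitable choice of signs of the exceptional classes. Put
$$
\kappa_0=\frac{4\delta}{\nu^2},\qquad
\gamma=N\Bigl(\alpha-\frac1{2N}\Bigr)^2=\frac1{4N\nu^2}.
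$$
By (\ref{degree}) we have $4\delta\leq2N-8$. This gives the inequality on which the
argument rests:
\begin{equation}\label{small}
\kappa_0+\gamma<1/\nu .
\end{equation}

\begin{lemma}\label{one}
Let $(W,S)$ be either $(X,D)$ or its union with $(Z,F)$ along $(S^3,K)$. Let $\M$ be the moduli
space on $(W,S)$ of energy $\kappa_0$ and dimension one, with limit $\theta$ on every end. After a
small perturbation, $\M$ is a 1-manifold with exactly one boundary point.
\end{lemma}
\pf We have $H_1(W)=0$ and $b_+(W)=0$. So the reducible instantons correspond to the classes
$c=(c_1,\ldots,c_\delta)\in H^2(W;\bZ)$: the line bundle with meridional holonomy $\zeta$ has harmonic
curvature in the class $c+\alpha[S]$, up to the sign convention for $[S]$. The energy is
$\sum(c_i+2\alpha)^2$. As $2\alpha<1/2$, this equals $\kappa_0$ for $c=0$ and is larger otherwise. Let
$A_0$ be the instanton with $c=0$.

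The deformation operator of $A_0$ has a diagonal part, which is unobstructed and contributes $-1$ to the
dimension, and a complex off-diagonal part. We claim that the latter has complex index one. This index is
additive, because the off-diagonal part of $\theta$ is acyclic. On $Z$ it is zero, by (\ref{index}),
(\ref{abelian}) and $\chi(E)=0$.

To find it on $X$, push a Seifert surface $G$ of $K$, of genus $g$, into $B^4$. Close up $(X,D)$ with
$-(B^4,G)$, over which the connection extends flatly. The bundle has $k=l=0$, so (I) gives dimension
$-1-2g$, and the off-diagonal index on the closed pair is $-g$. Now $\chi(B^4\setminus G)=2g$, and
$\sign(B^4\setminus G;\zeta^2)$ is the Levine--Tristram signature $\sigma_K(\zeta^2)$ \cite{vi}. By
(\ref{tau}), the only root of $\Delta_K$ on the short arc from $1$ to $\zeta^2$ is the simple root
$e^{2\pi i/N}$. By the cabling formula of \cite{lit}, the jump there is the first jump of a positive torus
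knot, so $\sigma_K(\zeta^2)=-2$. Then (\ref{index}) gives index $-g-1$ on $-(B^4,G)$. The index on $X$ is
therefore one, as claimed.

Thus $A_0$ lies in $\M$, and it persists as the only reducible under a small holonomy perturbation. Near it,
$\M$ is the quotient by $S^1$ of the zero set of an equivariant map $\bC^{b+1}\to\bC^b$. Perturb this map near
the origin so that its derivative there is surjective and its other zeros are regular. A neighborhood of the
reducible becomes the half-line $\bC/S^1$. The rest of $\M$ is a 1-manifold by (III).
\done

\begin{lemma}\label{flow}
For every top knot $L$, a connection on $\bR\times(S^3,L)$ from $\rho_L$ to $\theta$ has energy $\gamma$ modulo
$1/\nu$. Every non-constant trajectory of energy at most $\kappa_0$, for any knot of the two lists, runs from some
$\rho_L$ to $\theta$ and has energy $\gamma$.
\end{lemma}
\pf We use the method of Kirk and Klassen \cite{kk}. Join $\theta$ to $\rho_L$ by a path of flat connections on
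$Y_L$. Keep them diagonal near the boundary, with eigenvalues $e^{\pm2\pi i\alpha'}$ on $\mu$ and
$e^{\pm2\pi i\beta'}$ on $\lambda$. First move through abelian connections from $\alpha'=\alpha$ to
$\alpha'=1/(2N)$, with $\beta'=0$. Then follow $\rho_\vartheta$ until $\alpha'=\alpha$ again. On this part
$\beta'=\frac12-N\alpha'$, by (\ref{periph}).

Extend the path over the tubular neighborhood of $L$ by diagonal connections, changing $\alpha'$ to $\alpha$ as
the radius decreases. The form ${\rm tr}(F_A\wedge F_A)$ vanishes over $Y_L$. Over the neighborhood, Stokes'
theorem gives the energy
$$
\pm2\int(\alpha'-\alpha)\,d\beta'=\pm2N\int_{1/(2N)}^{\alpha}(\alpha-\alpha')\,d\alpha'=\pm\gamma .
$$
The sign depends only on orientation conventions. So the energy from $\rho_L$ to $\theta$ is $\epsilon\gamma$ modulo
$1/\nu$, with one sign $\epsilon$ for all $L$. In the opposite direction it is $-\epsilon\gamma$, and between equal
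limits it is $0$.

By (\ref{small}), no number in $(0,\kappa_0]$ is congruent to $0$ or to $-\gamma$. If $\epsilon=-1$, then no
non-constant trajectory of energy at most $\kappa_0$ ends at $\theta$. The moduli space of Lemma \ref{one} on $(X,D)$ would
then be a compact 1-manifold with one boundary point. Hence $\epsilon=1$, and both statements follow.
\done

A Fredholm section of index zero with compact zero set has an {\em Euler number} in $\bZ/2$, which counts the zeros of a
small generic perturbation. For a top knot $J$ of the second list, let $\mathcal R_J$ be the space of flat connections on
$(Z,F)$ with limit $\rho_K$ on the end $K$, limit $\rho_J$ on the end $J$, and limit $\theta$ on all other ends. It is the
unperturbed moduli space of energy zero with these limits. It is compact, and by (IV) all its points have the same formal
dimension.

\begin{lemma}\label{odd}
For some top knot $J$ of the second list, $\mathcal R_J$ has formal dimension zero and odd Euler number.
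\end{lemma}
\pf Take $\M$ on $W=X\cup Z$. By Lemma \ref{one} it has an odd number of ends. By Lemma \ref{flow} no trajectory of the
available energy starts at $\theta$, so nothing breaks off along the incoming ends $K_2,\ldots,K_m$. Along an outgoing end $J$,
only a single trajectory from $\rho_J$ to $\theta$ can break off. The solution that then remains on $W$ has an irreducible limit, so it
is regular. Counting dimensions shows that it is isolated and that only one end breaks.

Let $n_J$ be the number of isolated solutions on $W$ of energy $\kappa_0-\gamma$, with limit $\rho_J$ on the end $J$ and $\theta$ on the
others. Let $n'_J$ be the number, up to translation, of trajectories from $\rho_J$ to $\theta$ of energy $\gamma$ and dimension one. By (III)
the number of ends of $\M$ is $\sum_Jn_Jn'_J$. So $n_J$ is odd for some $J$.

We choose the metric on $W$ with a long neck along $(S^3,K)$, and examine the solutions counted by any $n_J$ as this neck is stretched. In a
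limit, consider the solution on $Z$ together with the trajectories on its ends other than $K$. Their total energy lies in $[0,\kappa_0]$. Compare
it with the flat connection $\theta$ on $Z$, using Lemma \ref{flow}. Modulo $1/\nu$ the total is $0$ if the limit on the end $K$ is $\rho_K$, and
it is $-\gamma$ if that limit is $\theta$. By (\ref{small}) the limit is $\rho_K$ and the total is zero. So there are no trajectories on these ends.
There are none on the neck either, since none ends at $\rho_K$.

By (III), $n_J$ is therefore the product of a count on $X$ and the number of isolated solutions on $Z$ that have energy zero and the limits of
$\mathcal R_J$. When $n_J$ is odd, so is this last number. Now scale the perturbation on $Z$ to zero. The solutions of energy zero stay in a compact
set, since no trajectory can break off. So that number is the Euler number of $\mathcal R_J$.
\done

\subsection{Flat $U(3)$ connections}

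Fix $J$ as in Lemma \ref{odd}. In particular $\mathcal R_J$ is not empty. For $t\in T$ and $\varrho\in\mathcal R_J$, the bundle $\varrho\otimes t$
is a flat orbifold bundle with acyclic limits. By (IV) its index does not depend on $\varrho$.

\begin{lemma}\label{three}
$\ind(\varrho\otimes t)\leq0$ for every $t\in T$.
\end{lemma}
\pf Consider orbifold $U(3)$ connections on $(Z,F)$ with meridional eigenvalues $\zeta t$, $\zeta^{-1}t$, $1$. On each end prescribe the limit
$(\sigma\otimes t)\oplus1$, where $\sigma$ is the limit used for $\mathcal R_J$. Its adjoint bundle is
$$
\ad\sigma\ \oplus\ \bR^2\ \oplus\ (\sigma\otimes t),
$$
so this limit is non-degenerate. Keep only the topological types that contain a flat connection. Divide by the gauge transformations that tend to the
identity on the end $K$, and to an element of the stabilizer of the limit on each other end. They act freely. With the usual weighted Sobolev norms the quotient
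is a Hilbert manifold, and $F_A^+$ is a Fredholm section over it.

The energy is zero, so the zeros of the section are flat. They form the set of homomorphisms $\pi_1(E)\to U(3)$ that equal $(\rho_K\otimes t)\oplus1$ on $Y_K$ and
have the prescribed conjugacy classes on the other exteriors. This set is compact.

The circle of matrices $\diag(1,1,z)$ stabilizes the limit on the end $K$, so it acts on the quotient and the section is equivariant. If some $z\neq1$ fixes the class of $A$,
then $A$ has a parallel automorphism with limit $\diag(1,1,z)$. Its eigenbundles split $A$ into parts of ranks two and one, and the whole circle fixes $A$. So the action is free
away from its fixed set.

At a fixed zero, the part of rank one is a character that is trivial on a meridian. It is trivial, because $H_1(E)=\bZ$. For the same reason the part of rank two has determinant
$t^2$. Thus the fixed zeros are exactly the connections $(\varrho\otimes t)\oplus1$ with $\varrho\in\mathcal R_J$. On the fixed set near them, the equation separates into the $SU(2)$
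equation and two abelian equations. Each abelian equation has one solution, which is regular, since $H_1(Z)=H_2(Z)=0$. So the section restricted to the fixed set has index zero and odd
Euler number. In the normal directions the circle acts by scalar multiplication, and the linearization is complex linear of index $d=\ind(\varrho\otimes t)$.

Suppose that $d>0$. We make three small equivariant perturbations of finite rank near the compact zero set. The first makes the fixed zeros regular within the fixed set, so that there is
an odd number of them. The second makes the normal linearization surjective at each of them, which is possible because $d\geq0$. The third achieves transversality where the action is free.
The zero set is now a closed manifold of dimension $2d$. Remove small balls around the fixed points and divide by the circle. We get a compact manifold whose boundary is an odd number of copies of
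$\bC P^{d-1}$. It carries a circle bundle that restricts to the Hopf bundle on each copy. The $(d-1)$st power of its Euler class evaluates to $1$ modulo 2 on the boundary. This is impossible for a
class that extends over the manifold.
\done

\subsection{Completion of the proof of Theorem \ref{gauge}}

For a top knot $L$ of either list and $t\in T$, take the term in (IV) of an incoming end $(S^3,L)$ with limit $\rho_L\otimes t$, and subtract the term for the limit $\theta\otimes t$. Call the
difference $h_L(t)$. It depends only on $t$ and on the metric fixed on $(S^3,L)$, so it is unchanged when the two lists are exchanged.

For $L=K$ take $L'=J$ from Lemma \ref{odd} and any $\varrho\in\mathcal R_J$. This gives the first statement of the theorem. The bundles $\varrho\otimes t$ and $\theta\otimes t$ have the same meridional
holonomy, and their limits differ only on the ends $K$ and $J$. So (IV) gives
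$$
\ind(\varrho\otimes t)-\ind(\theta\otimes t)=h_K(t)-h_J(t).
$$
Since $\chi(E)=0$, formulas (\ref{index}) and (\ref{abelian}) show that $\ind(\theta\otimes t)=0$, and then that
$$
\sign(E;\varrho\otimes t)=-2\ind(\varrho\otimes t)=2\,(h_J(t)-h_K(t)).
$$
By Lemma \ref{three} this number is non-negative, so it equals its absolute value. Exchanging the two lists only reverses the orientation of $E$, which does not affect the absolute value. This proves the second
statement.
\done

\end{document}
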